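\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\CC{{\mathcal C}}
\newcommand\EE{{\mathcal E}}
\newcommand\TT{{\mathcal T}}
\newcommand\sub{\subseteq}
\newcommand\eps{\varepsilon}
\newcommand\QS{\operatorname{QS}}
\newcommand\diam{\operatorname{diam}}
\newcommand\dist{\operatorname{dist}}
\newcommand\osc{\operatorname{osc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Rigidity of Menger sponges]{Local quasisymmetric rigidity of Menger sponges of arbitrarily large conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
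We consider the self-similar Menger curves in $\R^d$ obtained by Menger's rule from a symmetric set of digits. Suppose that the bars of the generating pattern are few, or that they are long compared with their width. We prove that every quasisymmetric map of a connected open subset of the sponge onto an open subset of any other sponge is a Euclidean similarity. The second class contains sponges of conformal dimension arbitrarily close to $d$. The proof combines an energy that is invariant under all homeomorphisms with a rigidity property of mirrors. For the classical sponge of base three we only reduce rigidity to an a priori distortion bound.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

\noindent
Fix integers $d\ge3$ and $N\ge3$. Let $A$ be a proper subset of $\{0,\dots,N-1\}$ that contains $0$ and is invariant under $a\mapsto N-1-a$, and put $k=\#A$. Cut $[0,1]^d$ into $N^d$ congruent cubes, index them by their digit vectors, and keep those whose digit vector has at most one entry outside $A$. Do the same in each cube that was kept, and continue indefinitely. We call the limit set $M=M(d,N,A)$ a \emph{sponge}. The \emph{standard sponges} are those with $A=\{0,N-1\}$, and $M(3,3,\{0,2\})$ is the classical Menger sponge. For $d=2$, the same rule with only the middle digit omitted from $A$ would give the square Sierpi\'nski carpets $S_p$.

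By Anderson's theorem \cite{An}, all sponges are homeomorphic to the Menger curve, and the homeomorphism group of this curve is transitive. We are interested in a finer equivalence relation. A homeomorphism $f$ between subsets of Euclidean spaces is \emph{$\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if
$$
|x-a|\le t|x-b|\quad\Longrightarrow\quad |f(x)-f(a)|\le\eta(t)\,|f(x)-f(b)|.
$$
It is \emph{quasisymmetric} if this holds for some $\eta$. We write $\QS(X)$ for the group of quasisymmetric homeomorphisms of $X$ onto itself.

Bonk and Merenkov \cite{BM13} showed that $\QS(S_3)$ consists of eight isometries, and that different carpets $S_p$ are not quasisymmetrically equivalent. They determined $\QS(S_p)$ for all $p$ in \cite{BM20}. In \cite{BM13} they also conjectured that a normalized quasisymmetric map between weak tangents of these carpets can exist only if the tangents are isometric. For other planar carpets see \cite{BKM,BLM,WW,ZS}. This theory rests on peripheral circles. Every homeomorphism permutes them, and so one can build from them a modulus that is exactly invariant.

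A Menger curve has no peripheral circles. Rigidity is known for the Menger curves that bound Fuchsian buildings, by work of Bourdon--Pajot \cite{BP00} and Xie \cite{Xi}, who use a Loewner metric on the boundary. No such metric is available for sponges, although Bourdon and Kleiner \cite{BK} established a combinatorial substitute for the classical one. Our main result is a Liouville theorem for two classes of sponges.

\begin{theorem}\label{T:Main}
For every $d\ge 3$ there is an integer $\ell_d$ with the following property. Suppose that $M=M(d,N,A)$ satisfies one of the conditions
\begin{itemize}
\item[(a)] $N\ge k^{d-1}+k$;
\item[(b)] any two elements of $A$ differ by at least $\ell_d$.
\end{itemize}
Let $M'$ be an arbitrary sponge, in any dimension. Then every quasisymmetric homeomorphism of a nonempty connected open subset of $M$ onto an open subset of $M'$ is the restriction of a Euclidean similarity.
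\end{theorem}

A \emph{weak tangent} of $M$ is a local Hausdorff limit of sets $N^{n_j}(M-p_j)$, where $p_j\in M$ and $n_j\to\infty$. The last part of the next statement is a strong form, for sponges, of the conjecture mentioned above.

\begin{corollary}\label{C:Global}
Let $M$ and $M'$ be as in Theorem~\ref{T:Main}.
\begin{itemize}
\item[(i)] $\QS(M)$ is the group of the $2^dd!$ symmetries of the cube. In particular, $M$ is not quasisymmetrically equivalent to the boundary of a hyperbolic group.
\item[(ii)] If $M$ and $M'$ are quasisymmetrically equivalent, then $M=M'$.
\item[(iii)] Every quasisymmetric map of a weak tangent of $M$ onto a weak tangent of $M'$ is a similarity.
\end{itemize}
\end{corollary}

Condition (a) covers the standard sponges with $N\ge 2^{d-1}+2$. The main point of (b) is that $\ell_d$ does not depend on $k$. Let $\CC\sub[0,1]$ be the Cantor set of numbers that have an expansion in base $N$ with all digits in $A$. Since $M$ contains $[0,1]\times\CC^{d-1}$, its conformal dimension is at least
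$$
1+(d-1)\frac{\log k}{\log N};
$$
see \cite{MT}. If $A$ is an arithmetic progression with difference $\ell_d$, this bound tends to $d$ as $k\to\infty$. So there are rigid sponges in $\R^3$ of conformal dimension arbitrarily close to $3$, and rigid self-similar Menger curves of arbitrarily large conformal dimension.

Theorem~\ref{T:Main} is the combination of two independent results. Call a sponge \emph{uniform} if there is a single $\eta$ such that every quasisymmetric self-map of every one of its weak tangents is $\eta$-quasisymmetric.

\begin{theorem}\label{T:Rigid}
An arbitrary sponge $M$ satisfies the conclusion of Theorem~\ref{T:Main} if and only if it is uniform.
\end{theorem}

\begin{theorem}\label{T:Uniform}
A sponge that satisfies {\rm(a)} or {\rm(b)} is uniform.
\end{theorem}

The classical Menger sponge satisfies neither (a) nor (b). Theorem~\ref{T:Rigid} applies to it, but we have not been able to show that it is uniform. So its rigidity is not proved here.

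We now describe the proofs and the plan of the paper. Section~\ref{S:Cells} collects elementary facts about sponges. In Section~\ref{S:Energy} we replace carpet modulus by the \emph{crossing energy} of a function $u$, a weighted count of the components of the sets $\{s<u<t\}$. It is a relative of the Kronrod--Reeb graph and of the total persistence of \cite{CEHM}, and it is invariant under all homeomorphisms. We show that it controls a Besov energy of the kind studied in \cite{BP03}. The difficulty is that these components might be long, and hence few. A long component has to run along a bar. Under (b), this forces the oscillation of $u$ to grow from one scale to the next, which is impossible for a function of finite energy. Theorem~\ref{T:Uniform} follows. For the general link between Besov norms and distortion see \cite{Bo}.

Theorem~\ref{T:Rigid} uses the local reflection symmetries of a sponge. In Section~\ref{S:Mirrors} we show that a mirror and a quasisymmetric image of a mirror must coincide if they stay close or share a piece. In Section~\ref{S:Discrete} we deduce that local quasisymmetric maps are discrete and have unique continuation. Here we use the Three-Circle Theorem of \cite{BM13} on planar sections. In Section~\ref{S:Proofs} discreteness produces functional equations, as in the scheme of \cite{BLM,BM20}. Our equations involve translations along a long row of cells, and they force the map to be affine.

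\section{Cells and weak tangents}\label{S:Cells}

\noindent
We fix a sponge $M$. Positive constants $C,c$ may depend on $M$, while $C_d$ depends only on $d$. Their values may change from line to line.

An \emph{$n$-cell} is the homothetic copy of $M$ in one of the cubes of side $N^{-n}$ kept in the construction. We call $n$ its \emph{level}, and the $(n+1)$-cells in it its \emph{children}. Vertices, edges, and facets of a cell $K$ are those of its cube, and $\lambda K$ is the concentric solid cube with $\lambda$ times the side length. A cell has all the symmetries of its cube.

The \emph{core} of $M$ is $\CC^d$, and its \emph{frame} is the set of points in $[0,1]^d$ with at most one coordinate outside $\CC$. The frame lies in $M$. It is a union of unit segments, and it contains the edges of the cube and the cores of all children. We transfer these terms to all cells. A \emph{gallery} is a finite sequence of $n$-cells in which consecutive cells have a common facet.

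In the definition of a weak tangent $Y$ we may pass to a subsequence along which the grids of each level converge. So $Y$ is a union of $n$-cells for every $n\in\Z$, and each bounded open subset of $Y$ is homothetic to an open subset of $M$. Limits of weak tangents, recentered at points of their own and rescaled by powers of $N$, are again weak tangents.

\begin{lemma}\label{L:Conn}
Let $X$ be $M$ or a weak tangent of $M$.
\begin{itemize}
\item[(i)] Any $x,y\in X$ are joined by a path of diameter at most $C|x-y|$. Any two $n$-cells that meet a given path are joined by a gallery of cells that meet this path.
\item[(ii)] If a rectangular box is a union of cubes of $n$-cells, then the part of $X$ in its interior is path connected.
\item[(iii)] There is $\Lambda\ge1$ such that in a weak tangent any two points at distance $r$ from $x$ are joined by a path in $\{y: r/\Lambda\le|y-x|\le\Lambda r\}$.
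\item[(iv)] $X$ has topological dimension one.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Any two children of a cell are joined by a gallery of children. It follows in the usual way that cells are path connected. Two points at distance less than $N^{-n}$ lie in $n$-cells with a common vertex. This gives the first claim.

For the second it suffices to join two $n$-cells containing a point $z$ by a gallery of cells containing $z$. For two children of the same cell, with digit vectors $a$ and $b$, change the entries of $a$ into those of $b$ one at a time. Begin with the position where $a$ is outside $A$, and end with the position where $b$ is outside $A$; if these positions agree, use any order. The general case follows by induction on the level, because cells with a common facet are mirror images of each other.

(ii) Given two points, take a level $m>n$ at which their cells avoid the boundary of the box, and join these cells by a gallery in the box. In each cell of the gallery, the vertices in the interior of the box span a face of the cube. Consecutive cells share such a vertex. So we can travel along edges.

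(iii) Use cells of diameter between $r/(2N)$ and $r/2$, and join the cells of the two points by a gallery within distance $Cr$ of $x$. The ball about $x$ whose radius is a tenth of the side length meets only edges issuing from a single vertex. The edges of the gallery form a graph that stays connected when this vertex and its edges are deleted.

(iv) Let $a\notin A$ be a digit and $t=a/(N-1)$. The hyperplane $x_i=t$ meets $M$ in a copy of $\CC^{d-1}$. The corresponding hyperplanes of the $n$-cells cut $X$ into small pieces with totally disconnected boundaries.
\end{proof}

We will often \emph{blow up} maps, in the following sense. Let $g_j$ be $\eta$-quasisymmetric homeomorphisms between open subsets of sponges from a fixed finite list. Suppose that the domain of $g_j$ contains the ball $B(x_j,R_js_j)$, where $R_j\to\infty$ and $R_js_j\le1$. Rescale the source about $x_j$ by a power of the base comparable to $1/s_j$. Rescale the target about $g_j(x_j)$ so that the image of $B(x_j,s_j)$ has diameter comparable to $1$. By the Arzel\`a--Ascoli theorem a subsequence converges, together with the inverse maps, to an $\eta$-quasisymmetric map of one weak tangent onto another.

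The limit is onto because of the following fact, which we will also use directly: the image of a ball $B$ in the domain contains a ball about the image of the center with radius comparable to $\diam g_j(B)$. Indeed, the image of $\frac12B$ is open, and its boundary is at a definite relative distance from the image of the center. Now apply Lemma~\ref{L:Conn}(i).

\section{Crossing energy}\label{S:Energy}

\noindent
In this section $M$ satisfies (a) or (b), and $Y$ is a weak tangent of $M$. The number $\ell_d$ will be chosen in the proof of Proposition~\ref{P:Lower}. Put $p=2$ in case (a), and $p=d$ in case (b).

There are an increasing homeomorphism $\varphi$ of $[0,1]$ and a number $\lambda<1$ such that
\begin{equation}\label{E:phi}
\sum_{K\text{ an $n$-cell of }M}\osc(\varphi(x_1),K)^p=\lambda^n\qquad(n\ge0).
\end{equation}
In case (b) take $\varphi(x)=x$. In case (a) let $m_a$ be the number of children of $M$ with first digit $a$. Then $m_a=k^{d-1}$ for the $N-k$ digits $a\notin A$, and so $1/\lambda:=\sum_a 1/m_a>1$. Take for $\varphi$ the distribution function of the measure under which the digits are independent and $a$ has probability $\lambda/m_a$.

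All functions $u\colon Y\to[0,1]$ below are continuous and have compact support. We write $\omega_K=\osc(u,K)$ and
$$
\EE_n(u)=\sum_{K\text{ of level}\ \ge n}\omega_K^p .
$$
We say that $u$ has \emph{finite energy} if this sum is finite for one, and hence for every, $n\in\Z$. We call $u$ \emph{monotone} if $\{u>t\}$ and $\{u<t\}$ are connected for all $t\in(0,1)$.

Let $I$ be an open dyadic interval whose closure lies in $(0,1)$. A \emph{crossing component} over $I$ is a component of $u^{-1}(I)$ that $u$ maps onto $I$. If $I=(s,t)$, then every path from $\{u\le s\}$ to $\{u\ge t\}$ meets such a component. Their number $\nu(I)$ is finite by uniform continuity. The \emph{crossing energy} of $u$ is
$$
\TT(u)=\sum_I \nu(I)\,|I|^p .
$$
Both $\TT(u)$ and monotonicity are unchanged if we compose $u$ with a homeomorphism of $Y$.

\begin{lemma}\label{L:Finite}
If $u$ has finite energy and $g\in\QS(Y)$, then $u\circ g$ has finite energy.
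\end{lemma}

\begin{proof}
For a cell $K$, cover the connected set $g(K)$ by boundedly many cells $K'$ that meet it and have diameter comparable to $\diam g(K)$. Then $\osc(u\circ g,K)\le\sum\omega_{K'}$. A given $K'$ is used boundedly often, because the cells $K$ that use it meet $g^{-1}(K')$ and have diameter comparable to that of this set. The last bound depends on $g$, which does not matter here.
\end{proof}

\begin{lemma}\label{L:Cutoff}
There is $\eps_0\in(0,1/2)$ with the following property. If $x,a,b\in Y$ and $0<|x-a|\le\eps_0|x-b|$, then there is a monotone function $u$ of finite energy with $u(x)=u(a)=1$, $u(b)=0$, and $\TT(u)\le C$.
\end{lemma}

\begin{proof}
After rescaling we may assume that $r=|x-b|\in[1,N)$. Let $K\ni x$ be a cell of a fixed level, so fine that $5K\sub B(x,1/\Lambda)$. Let $u_0$ be the minimum of $d$ functions of one coordinate each, built from copies of $\varphi$ and $1-\varphi$, with $u_0=1$ on $3K$ and $u_0=0$ outside $5K$. By \eqref{E:phi} we have $\EE_0(u_0)\le C$.

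If $\eps_0$ is small, then $x$ and $a$ lie on a path $E\sub 3K$. Let $F$ be the path component of $b$ in $Y\setminus B(x,r/\Lambda)$. By Lemma~\ref{L:Conn}(iii) it contains $Y\setminus B(x,r)$. Define
$$
u_1(z)=\sup_{\gamma\colon z\to E}\ \min_\gamma u_0,\qquad u(z)=\inf_{\gamma\colon z\to F}\ \max_\gamma u_1,
$$
where $\gamma$ ranges over paths. Neither operation increases the oscillation on a path connected set. So $u$ is continuous and $\EE_0(u)\le C$. Moreover $u\ge u_1$, $u=1$ on $E$, and $u=0$ on $F$.

The sets $\{u_1>t\}$ and $\{u<t\}$ are connected by construction. If $u(z)>t'>t$, follow a path from $z$ towards $F$ until it first meets $\{u_1\ge t'\}$. Along the way $u\ge t'$. So $z$ is joined to $\{u_1>t\}$ within $\{u>t\}$, and $u$ is monotone.

To bound $\TT(u)$, choose in each crossing component over $I$ a point where $u$ equals the midpoint of $I$, and a nested sequence of cells of levels $0,1,\dots$ containing it. The first of these cells that is mapped into $I$ lies in the component. So different components get different cells. Those of level $0$ are bounded in number, and contribute at most $C\sum_I|I|^p\le C$. Any other one has a parent $K$ such that $u(K)$ contains the midpoint of $I$ and $|I|\le2\omega_K$. For a given $K$ there are at most $3\omega_K/h$ such intervals of length $h$. Summing over dyadic $h\le 2\omega_K$ we obtain $\TT(u)\le C+C\EE_0(u)\le C$.
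\end{proof}

The main estimate goes in the opposite direction.

\begin{proposition}\label{P:Lower}
Suppose that $u$ is monotone, has finite energy, and satisfies $\diam\{u=1\}>3\sqrt d\,N^{-n}$. Then $\EE_n(u)\le C\,\TT(u)$.
\end{proposition}

Until this is proved we fix such a function $u$, and all cells have level at least $n$. Put $\kappa=1/(10\sqrt d\,N)$. Let $K$ be a cell of side $r$. We call $I$ \emph{good} for $K$ if every point of $3K$ that lies in a crossing component over $I$ is within distance $\kappa r$ of a crossing component over $I$ of diameter at least $r/\kappa$. Otherwise $I$ is \emph{bad} for $K$.

\begin{lemma}\label{L:Bad}
Each interval $I$ is bad for at most $C\nu(I)$ cells.
\end{lemma}

\begin{proof}
In each crossing component over $I=(s,t)$ mark two points whose distance is at least half its diameter. Let $Z$ be the set of marked points. We claim that if $I$ is bad for a cell $K$ of side $r$, then two points of $Z$ within distance $Cr$ of $K$ are at distance at least $cr$ from each other.

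Let $x$ be a point at which goodness fails, and let $V$ be its component. Then $\diam V<r/\kappa$. Put $\eps=\kappa/(4\Lambda^2)$. If $\diam V\ge\eps r$, the marked points of $V$ will do.

Otherwise consider the sphere of radius $\kappa r/\Lambda$ about $x$. For $t'\in I$ the sets $\{u>t'\}$ and $\{u<t'\}$ are connected, meet $V$, and have diameter greater than $2r$. So they meet this sphere. By compactness, so do $\{u\ge t\}$ and $\{u\le s\}$. By Lemma~\ref{L:Conn}(iii), some crossing component $V'$ has a point whose distance from $x$ lies between $4\eps r$ and $\kappa r$. Again $\diam V'<r/\kappa$. If $\diam V'\ge\eps r$, we use its two marked points. If not, we use one marked point from each of $V$ and $V'$. The claim follows.

Choose an increasing family of maximal $(c/4)N^{-m}$-separated subsets $Z_m\sub Z$, $m\in\Z$. If $I$ is bad for an $m$-cell $K$, then $Z_m$ has two distinct points within distance $CN^{-m}$ of $K$. They cannot both belong to $Z_{m-m_0}$, where $m_0$ is a suitable constant. Charge $K$ to one that does not. A point of $Z$ is charged only at the $m_0$ levels starting with the one at which it enters the family, and by boundedly many cells of each level.
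\end{proof}

In case (b) we need a discrete form of the oscillation estimate for monotone functions in $W^{1,d}(\R^d)$. A \emph{bar} of a cell is a row of children in which $d-1$ digits are fixed elements of $A$, while the remaining digit runs from one element of $A$ to the next, both included. Its first and last cells are its \emph{ends}. Every child belongs to a bar. For a bar $e$ put $\rho_e=\osc(u,e)$.

\begin{lemma}\label{L:Gehring}
In case {\rm(b)} we have $\omega_K^d\le C_d\sum_e\rho_e^d$, where the sum is over the bars of the cells in $3K$ that have the same level as $K$.
\end{lemma}

\begin{proof}
Normalize so that these cells have unit cubes of $\Z^d$, and let $Q$ be the union of their cubes. Let $\psi\colon[0,1]\to[0,1]$ collapse the $k$ intervals $[a/N,(a+1)/N]$, $a\in A$, to the points $j/(k-1)$, $0\le j<k$, in order, and be linear in between. Extend it by $\psi(x+1)=\psi(x)+1$, and let $\Psi$ be the map given by $\psi$ in each coordinate. It maps the bars onto the edges of the grid of mesh $1/(k-1)$ in $Q$.

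The ends of bars that are mapped to a given grid vertex have a common point. Give this vertex the value of $u$ at such a point, and interpolate multilinearly. We obtain a Lipschitz function $v$ on $Q$. With $\rho=(\sum_e\rho_e^d)^{1/d}$ we have
$$
\|\nabla v\|_{L^d(Q)}\le C_d\rho,\qquad |v\circ\Psi-u|\le C_d\rho\ \text{ on every bar}.
$$
The mesh does not enter, because the $L^d$-norm of a gradient in $\R^d$ is scale invariant. By Lemma~\ref{L:Conn}(i) the unit cubes of $Q$ are connected through facets. So the means of $v$ over these cubes differ by at most $C_d\rho$.

We may assume that $\omega_K>0$. By monotonicity there is a path in $3K$ from $K$ to the boundary of $3K$ on which $u>\max_Ku-\omega_K/4$. Its image under $\Psi$ has diameter at least $1$, and so has Hausdorff $1$-content at least $3^{-d}$ in one of the unit cubes. By the standard capacity estimate for sets of positive content (see \cite[Theorem~5.9]{HK}), this image contains a point at which $v$ is within $C_d\rho$ of its mean over that cube. The same holds for a path on which $u<\min_Ku+\omega_K/4$. Hence $\omega_K/2\le C_d\rho$.
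\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Lower}]
We will find $\theta\in(0,1/2)$ and $m\ge1$, depending only on $M$, with the following property. Let $K$ be a cell with $\omega_K>0$, and let $h$ be the power of $2$ with $\theta\omega_K\le h<2\theta\omega_K$. If all intervals of length $h$ are good for $K$, then
\begin{equation}\label{E:Growth}
\omega_K^p\le\frac1{2\cdot5^d}\sum_{K'}\omega_{K'}^p ,
\end{equation}
where $K'$ ranges over the cells in $5K$ that are $m$ levels finer than $K$.

This implies the proposition. Indeed, if some $I$ of length $h$ is bad for $K$, then $\omega_K^p\le\theta^{-p}|I|^p$. Each $K'$ occurs in \eqref{E:Growth} for at most $5^d$ cells $K$. Summing over $K$ and using Lemma~\ref{L:Bad} we get
$$
\EE_n(u)\le C\theta^{-p}\TT(u)+\tfrac12\EE_n(u),
$$
and $\EE_n(u)$ is finite.

We use two counting facts. The image of a connected set on which $u$ has oscillation $\rho$ contains at least $\rho/h-3$ of our intervals of length $h$ together with their endpoints. The image of a cell $K'$ meets at most $\omega_{K'}/h+2$ of them.

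\smallskip\noindent
\emph{Case} (a). Normalize so that $K$ has side $1$ and integer vertices. Extend $\varphi$ by $\varphi(x+1)=\varphi(x)+1$, and put $w(K')=\sum_i\osc(\varphi(x_i),K')$. Then $\sum_{K'}w(K')^2\le C\lambda^m$ by \eqref{E:phi}.

Let $I$ be an interval of length $h$ in $u(K)$. Since $I$ is good, $u^{-1}(I)$ contains a path from $3K$ to the boundary of $5K$. The sum of $w$ over the cells $K'$ that meet this path is at least $1$. Summing over $I$ gives
$$
\omega_K-3h\le\sum_{K'}w(K')(\omega_{K'}+2h).
$$
If $\theta$ is small depending on $m$, the Cauchy--Schwarz inequality yields $\omega_K^2\le C\lambda^m\sum\omega_{K'}^2$. For large $m$ this is \eqref{E:Growth}.

\smallskip\noindent
\emph{Case} (b). Here $m=1$. Write $\ell=\ell_d\ge10$, and normalize so that the children of $K$ have side $1$. For a bar $e$ as in Lemma~\ref{L:Gehring}, with ends $K_1$ and $K_2$, let $\mathcal N(e)$ be the set of cells of side $1$ in $(2\ell+1)K_1\cup(2\ell+1)K_2$. They lie in $5K$.

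Among any $2\ell+1$ consecutive integers at most six belong to $A+N\Z$. Therefore $\#\mathcal N(e)\le C_d\ell$, and each cell belongs to $\mathcal N(e)$ for at most $C_d$ bars $e$.

Let $I$ be an interval of length $h$ in $u(e)$. Since $I$ is good, there is a connected set $V\sub u^{-1}(I)$ at distance less than $1$ from $e$ that is not contained in $5K$. It must meet $9K_1\cup 9K_2$. Indeed, in the open slab between the two ends, $Y$ lies in a union of disjoint parallel columns of width at most $2$. A column at distance less than $1$ from $e$ can be left only through $9K_1$ or $9K_2$.

It follows that $V$ meets at least $\ell-5$ cells of $\mathcal N(e)$. Summing over $I$ gives
$$
(\ell-5)(\rho_e-3h)\le\sum_{K'\in\mathcal N(e)}(\omega_{K'}+2h).
$$
By H\"older's inequality,
$$
\rho_e^d\le\frac{C_d}{\ell}\sum_{K'\in\mathcal N(e)}\omega_{K'}^d+C_dh^d .
$$
We sum over $e$ and apply Lemma~\ref{L:Gehring}:
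$$
\omega_K^d\le\frac{C_d}{\ell}\sum_{K'}\omega_{K'}^d+C\theta^d\omega_K^d .
$$
Now choose $\ell_d\ge4\cdot5^dC_d$, and then $\theta$ with $C\theta^d\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Uniform}]
Let $g\in\QS(Y)$, and let $x,a,b,u$ be as in Lemma~\ref{L:Cutoff}. The function $u\circ g^{-1}$ is monotone, has finite energy, and has crossing energy at most $C$. Let $n$ be the least integer with $3\sqrt d\,N^{-n}<|gx-ga|$. By Proposition~\ref{P:Lower} we have $\EE_n(u\circ g^{-1})\le C$, with $C$ independent of $g$.

If $N^{-m}>|gx-gb|$, then $gx$ and $gb$ lie in intersecting $m$-cells, and the oscillation of $u\circ g^{-1}$ on one of them is at least $1/2$. So there are only boundedly many such $m\ge n$. This gives a constant $H$, depending only on $M$, with
\begin{equation}\label{E:Weak}
|x-a|\le\eps_0|x-b|\quad\Longrightarrow\quad|gx-ga|\le H|gx-gb|.
\end{equation}

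The rest is routine. Suppose that $0<|x-a|\le\eps_0^{2m}|x-b|$ and $|gx-ga|\ge|gx-gb|=:r$. Choose $a_1,\dots,a_m\in Y$ with $|x-a_i|=\eps_0^{2i-1}|x-b|$. By \eqref{E:Weak} the points $ga_i$ are within distance $Hr$ of $gx$, and for $i<j$ we have
$$
|ga_i-ga_j|\ge|gx-ga_j|/H\ge r/H^2.
$$
Hence $m$ is bounded. So there is $\delta>0$ such that $0<|x-a|\le\delta|x-b|$ implies $|gx-ga|<|gx-gb|$. Applied to $g^{-1}$, this says that $|x-a|\le|x-b|$ implies $|gx-ga|\le\delta^{-1}|gx-gb|$. Since $Y$ is connected and doubling, $g$ is $\eta$-quasisymmetric with $\eta$ depending only on $M$ \cite[Theorem~10.19]{He}.
\end{proof}

\section{Mirrors in weak tangents}\label{S:Mirrors}

\noindent
From now on $M$ is an arbitrary uniform sponge. Let $Y$ be a weak tangent, and give $\QS(Y)$ the topology of locally uniform convergence.

For $x\ne y$ the map $g\mapsto(gx,gy)$ from $\QS(Y)$ to the space of pairs of distinct points is proper, by the Arzel\`a--Ascoli theorem. So $\QS(Y)$ is locally compact. A subgroup under which $x$ and $y$ have bounded orbits has compact closure. Indeed, if $|gx-gy|$ became small on the subgroup, then $g^{-1}x$ or $g^{-1}y$ would become large.

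The group $\QS(Y)$ is totally disconnected. To see this, let $g\ne\operatorname{id}$, and choose a small square $\gamma$ made of edges of a cell with $\gamma\cap g(\gamma)=\emptyset$. Since $\dim Y=1$, there is a continuous map $\phi$ of $Y$ to the circle that has degree one on $\gamma$ and is constant on $g(\gamma)$ \cite[Theorem~VI.4]{HW}. The degree of $\phi\circ h|_\gamma$ is a locally constant function of $h\in\QS(Y)$, and it separates $g$ from the identity.

Quotients of a totally disconnected locally compact group by closed subgroups are totally disconnected. So the orbit of every pair of distinct points under $\QS(Y)$ is totally disconnected.

A \emph{grid hyperplane} for $M$ has the form $x_i=a$ or $x_i-x_j=a$, where $a\in\Z[1/N]$. A grid hyperplane for $Y$ is a hyperplane in one of these directions that contains grid vertices of every level. If we blow up $M$ at points on a fixed grid hyperplane, we obtain a grid hyperplane for the weak tangent.

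Suppose that the reflection $\sigma$ in a grid hyperplane $P$ preserves $Y$. Then we call $F=Y\cap P$ a \emph{mirror}, and the parts $Y^+$ and $Y^-$ of $Y$ in the two open half-spaces its \emph{sides}. A grid cube that meets $P$ has an edge in $P$. A grid cube with vertices on both sides is invariant under $\sigma$. Every point of $F$ lies in the closure of both sides.

\begin{lemma}\label{L:Sides}
Let $x,y\in Y^+$ have distance at least $\rho>0$ from $F$. Then they are joined by a path in $Y^+$ that has distance at least $c\rho$ from $F$ and diameter at most $C(|x-y|+\rho)$.
\end{lemma}

\begin{proof}
Use cells of diameter between $\rho/(2N)$ and $\rho/2$. Join the cells of $x$ and $y$ by a gallery as in Lemma~\ref{L:Conn}(i), and reflect those of its cells that have no vertex in $Y^+$. In the new sequence, consecutive cells share a vertex in $Y^+$. The vertices of a cube that lie in an open half-space span a connected subgraph of its edge graph. So we can travel along edges in $Y^+$, and these have distance at least $c\rho$ from $P$.
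\end{proof}

Let $E\sub Y$ be a mirror or a straight line. For every $x\in E$ and $R>0$ there is $y\in E$ with $R\le|x-y|\le CR$. Comparing with two such points, we see:

\smallskip
\noindent$(*)$ \emph{If $h\in\QS(Y)$ moves each point of $E$ by at most $D$, then $h$ and $h^{-1}$ move each point within distance $R$ of $E$ by at most $C(D,R)$.}

\begin{lemma}\label{L:Bounded}
If $g\in\QS(Y)$ has bounded displacement on $E$, then the powers of $g$ have uniformly bounded displacement on $E$. In particular, they form a group with compact closure.
\end{lemma}

\begin{proof}
By $(*)$ it is enough to treat positive powers. Suppose that some positive power moves $x_j\in E$ by at least $R_j$, where $R_j\to\infty$. Choose $y_j\in E$ with $3R_j\le|x_j-y_j|\le CR_j$. Let $m_j$ be the first exponent for which $x_j$ or $y_j$ is moved by at least $R_j$.

For $0\le i<m_j$ the distance between $g^ix_j$ and $g^iy_j$ is comparable to $R_j$. The map $g^i$ is $\eta$-quasisymmetric, and $|gx_j-x_j|$ is bounded. So $|g^{i+1}x_j-g^ix_j|=o(R_j)$, uniformly in $i$. The same holds for $y_j$.

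Rescale about $x_j$ by a power of $N$ comparable to $1/R_j$, and pass to a limit $Y_\infty$. The chains $(g^ix_j,g^iy_j)$, $0\le i<m_j$, subconverge to a continuum with more than one point. It lies in the orbit of a pair of distinct points under $\QS(Y_\infty)$. This is impossible.
\end{proof}

The next proposition is the source of rigidity.

\begin{proposition}\label{P:Mirror}
Let $F$ be a mirror in $Y$ with reflection $\sigma$. Let $F'$ be the image of a mirror under a quasisymmetric map of some weak tangent of $M$ onto $Y$, and let $\sigma'\in\QS(Y)$ be the conjugate of its reflection. Each of the following conditions implies that $F'=F$.
\begin{itemize}
\item[(i)] The map $\sigma\sigma'$ fixes two points, one of which is not in $F$.
\item[(ii)] The Hausdorff distance between $F$ and $F'$ is finite.
\item[(iii)] The sets $F$ and $F'$ agree in a neighborhood of a common point.
\end{itemize}
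\end{proposition}

\begin{proof}
Let $G$ be the closure of the group generated by $g=\sigma\sigma'$. It is abelian, and conjugation by $\sigma$ inverts its elements. We first prove that $F'=F$ under the assumption
\begin{equation}\label{E:Orbit}
G\text{ is compact, and some orbit }Ga\text{ lies in one side of }F.
\end{equation}
Say $Ga\sub Y^+$. Let $W$ be the union of the fixed sets of the involutions $\sigma h$, $h\in G$. It is closed, it is invariant under $G$ and $\sigma$, and it contains $F$ and $F'$. It does not contain $a$, because $\sigma h(a)\in Y^-$.

Suppose that $W$ meets $Y^+$. Since $Y^+$ is path connected, there is a path $\gamma$ in $Y^+$ from $a$ to a point $y\in W$ that meets $W$ only in $y$. Let $\sigma h$ fix $y$. The path $\sigma h(\gamma)$ runs from $Y^-$ to $y\in Y^+$, and it also meets $W$ only in $y$. So it avoids $F$, which is absurd.

Hence $W=F$, and $F'\sub F$. The complement of $F'$ has two components, and $Y^+\cup Y^-$ is dense. So $Y^+$ and $Y^-$ lie in different components. Every point of $F$ is in the closure of both, and therefore belongs to $F'$.

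It remains to verify \eqref{E:Orbit}. In case (i) it is clear.

In case (ii), every point of $F$ is at bounded distance from two points of $F'$ that are at distance at least $1$ from each other. So $\sigma'$ and $g$ have bounded displacement on $F$. By Lemma~\ref{L:Bounded} the group $G$ is compact. By $(*)$, the elements of $G$ and the map $\sigma'$ take points far from $F$ to points far from $F$, uniformly.

By Lemma~\ref{L:Sides}, all points of $Y^+$ that are far from $F$ lie in one component of $Y\setminus F'$. The same is true for $Y^-$. These two components are different, since $\sigma'$ interchanges the components and takes far points to far points. Thus $g$ and $g^{-1}$ do not change the side of a point far from $F$. Any point $a$ that is far enough from $F$ satisfies \eqref{E:Orbit}.

In case (iii), let $q$ be the common point. The group $G$ fixes $F$ pointwise near $q$, and so it is compact. By Lemma~\ref{L:Sides}, the points of $Y^+$ near $q$ lie in one component of $Y\setminus F'$, and so do those of $Y^-$. These components are different, since $q$ is in the closure of both components. So $g$ and $g^{-1}$ preserve sides near $q$. If $a\in Y^+$ is very close to $q$, then $Ga$ stays near $q$ by equicontinuity. It lies in the closure of $Y^+$ and contains no fixed point of $G$ in $F$. So it lies in $Y^+$.
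\end{proof}

\section{Discreteness and unique continuation}\label{S:Discrete}

\noindent
A \emph{local map} is a quasisymmetric homeomorphism between open subsets of $M$. A grid hyperplane $P$ is a \emph{mirror at} $q\in M\cap P$ if its reflection preserves $M$ near $q$. A local map $g$ \emph{preserves $P$ near $q$} if for all $x\in M$ near $q$ we have $x\in P$ exactly when $g(x)\in P$.

A point is a \emph{full vertex} if it is a vertex of $2^d$ cells of the same level. The point $(N^{-1},N^{-2},\dots,N^{-d})$ is one: in the cubes of level $d$ around it, only the $i$th coordinate can have its $i$th digit outside $\{0,N-1\}$. So every cell contains a full vertex. The $d$ coordinate hyperplanes through a full vertex are mirrors at it.

We first show that certain approximate coincidences are exact.

\begin{lemma}\label{L:Stable}
Let $g_j$ be local maps with a common distortion function. Let $B_j$ be balls in $M$ of radii $r_j\le 1/3$ such that $3B_j$ lies in the domain and in the range of $g_j$.
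\begin{itemize}
\item[(i)] Suppose that all domains and ranges lie in a ball of $M$ that is invariant under the reflection in a grid hyperplane $P$. Put $F=M\cap P$, and let $F_j$ be the image under $g_j$ of the part of $F$ in its domain. If $\dist(x,F)+\dist(x,F_j)=o(r_j)$ uniformly on $(F\cup F_j)\cap2B_j$, then $F_j\cap B_j=F\cap B_j$ for large $j$.
\item[(ii)] Let $E$ be a segment in $M$ whose endpoints are outside $3B_j$. Suppose that $g_j(E\cap2B_j)\sub E$, and that $|g_j(x)-x|=o(r_j)$ uniformly on $E\cap2B_j$. Then $g_j$ is the identity on $E\cap B_j$ for large $j$.
\item[(iii)] Let $\Pi$ be a coordinate $2$-plane through a full vertex, and suppose that the balls $3B_j$ lie in the interior of the union of the $2^d$ cubes at this vertex. Put $E=M\cap\Pi$. Suppose that $g_j$ and $g_j^{-1}$ map $E\cap2B_j$ into $E$, and that $|g_j(x)-x|=o(r_j)$ uniformly on $E\cap2B_j$. Then $g_j$ is the identity on $E\cap B_j$ for large $j$.
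\end{itemize}
\end{lemma}

\begin{proof}
In each case let $\delta_j$ be the function that is assumed to be small, and let $\eps_jr_j$ be its supremum. Suppose that $\delta_j$ is positive at some point of $B_j$ for infinitely many $j$. Put $R_j=\eps_j^{-1/2}$.

Start at such a point. Whenever there is a point $y$ within distance $R_j\delta_j(x)$ of the current point $x$ with $\delta_j(y)>2\delta_j(x)$, move to $y$. This process stops, and the total distance traveled is at most $2R_j\eps_jr_j=o(r_j)$. We arrive at points $x_j$ with $s_j=\delta_j(x_j)>0$ such that $B(x_j,R_js_j)\sub2B_j$ and $\delta_j\le2s_j$ on this ball. Now blow up at $x_j$ at the scale $s_j$, and call the resulting weak tangent $Y$.

In case (i) we blow up the maps $g_j^{-1}$. The sets $F$ and $F_j$ converge to a mirror in $Y$ and a quasisymmetric image of a mirror. These are distinct and at finite Hausdorff distance, contrary to Proposition~\ref{P:Mirror}(ii).

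In the other two cases we can use the same rescaling in the source and in the target. The limit $g\in\QS(Y)$ has bounded displacement on the limit $E_\infty$ of $E$, maps $E_\infty$ onto itself, and is not the identity there.

In case (ii) the set $E_\infty$ is a line, and $g$ is increasing on it. By Lemma~\ref{L:Bounded}, $g$ generates a group with compact closure. But a compact group of increasing homeomorphisms of a line is trivial.

In case (iii) the set $E_\infty\cup\{\infty\}$ is a Sierpi\'nski carpet of measure zero. Its bounded complementary regions are rectangles of finitely many shapes, and there are arbitrarily large ones. There is at most one unbounded region, a quadrant or a half-plane. A rectangle removed at level $n$ has distance at least $N^{-n}$ from all other regions removed at this or an earlier level. So the peripheral circles are uniformly relatively separated uniform quasicircles, and this remains true in the spherical metric as in \cite[Lemma~7.1]{BM13}.

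Since $g$ has bounded displacement, it maps the boundary of every large rectangle to itself with degree one. The Three-Circle Theorem \cite[Corollary~4.4]{BM13} says that an orientation-preserving quasisymmetric self-map of such a carpet that preserves three peripheral circles is the identity. This is again a contradiction.
\end{proof}

In a sponge with thin bars, a bar cannot be crossed inside coordinate mirrors. We use diagonal mirrors for this purpose. Let $q$ be a fixed point of $g$ on a segment $L$. We say that $g$ \emph{does not reverse $L$ at $q$} if there are points $x\in L\setminus\{q\}$ arbitrarily close to $q$ with $(g(x)-q)\cdot(x-q)>0$.

\begin{lemma}\label{L:Line}
Let $L\sub M$ be an open segment in the domain of a local map $g$. Let $P_1,\dots,P_m$ be grid hyperplanes that are mirrors at every point of $L$. Assume that near each point of $L$, every connected subset of $M\cap P_1\cap\dots\cap P_m$ that meets $L$ lies in $L$.

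Suppose that $q\in L$ is a non-isolated fixed point of $g$, that $g$ preserves each $P_i$ near $q$, and that $g$ does not reverse $L$ at $q$. Then $g$ is the identity on $L$.
\end{lemma}

\begin{proof}
Near $q$ the map $g$ takes $L$ into itself and is increasing. Blow up at $q$, at the scales $r_j\to0$ given by the distances from $q$ to other fixed points. The limit fixes two points, and so it generates a group with compact closure. It is increasing on the limit of $L$, and hence is the identity on this line. By Lemma~\ref{L:Stable}(ii), $g$ is the identity on $L$ near $q$.

Let $J\sub L$ be the largest open segment containing $q$ on which $g$ is the identity, and near each point of which $g$ preserves all $P_i$. Suppose that $J$ has an endpoint $q_*\in L$. If $g$ preserves all $P_i$ near $q_*$, then the previous paragraph applies at $q_*$, and $J$ was not maximal.

So assume that $g$ does not preserve $P=P_i$ near $q_*$, and restrict $g$ to a small neighborhood of $q_*$. Let $q_j\in J$ tend to $q_*$. Let $r_j$ be the radius of the largest open ball about $q_j$ in which $M\cap P$ agrees with its image. Then $0<r_j\le|q_j-q_*|$.

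Blow up at $q_j$ at the scale $r_j$. We obtain a mirror and a quasisymmetric image of it that agree near the origin. By Proposition~\ref{P:Mirror}(iii) they are equal. By Lemma~\ref{L:Stable}(i), the set $M\cap P$ agrees with its image in $B(q_j,2r_j)$ for some $j$. This contradicts the choice of $r_j$.
\end{proof}

In the next lemma we apply a homothety so that the grid of some level becomes $\Z^d$.

\begin{lemma}\label{L:Rod}
Let $2\le m\le d-1$, and let $\alpha<\beta$ be integers. Suppose that
$$
R=[0,1]^m\times[\alpha,\beta]\times[-1,1]^{d-m-1}
$$
is a union of cubes of cells, and that $M\cap R$ lies in the domain of a local map $g$. Let $t\in(\alpha,\beta)$. Assume that $g$ fixes each point of $\CC^m\times\{t\}\times\{0\}$. Assume also that at each of these points in the interior of $R$, the map $g$ preserves the hyperplanes $x_i=0$, $i>m+1$, nearby, and does not reverse the segment in the direction of $x_{m+1}$. Then $g$ is the identity on $\CC^m\times[\alpha,\beta]\times\{0\}$.
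\end{lemma}

\begin{proof}
Consider the points $y=y^0+N^{-n}(s,\dots,s)$, where each coordinate of $y^0$ has the form $\sum_{l=1}^n a_lN^{-l}$ with $a_l\in A$, and $s\in\CC\cap(0,1)$. They are dense in $\CC^m$. So it suffices to treat $L=\{y\}\times(\alpha,\beta)\times\{0\}$. This segment lies in the interior of the box
$$
(y^0+[0,N^{-n}]^m)\times[\alpha,\beta]\times[-N^{-n},N^{-n}]^{d-m-1},
$$
which is a union of cubes of cells of side $N^{-n}$. Hence the hyperplanes $x_i-x_{i+1}=y_i^0-y_{i+1}^0$ for $i<m$, and $x_i=0$ for $i>m+1$, are mirrors at every point of $L$.

If a point of $M$ has two equal coordinates, then their common value lies in $\CC$. So within the box, the part of $M$ in the intersection of our hyperplanes is the product of a Cantor set and an interval, and $L$ is one of its components.

By Lemma~\ref{L:Line} we only have to show that $g$ preserves each of the diagonal hyperplanes $P$ near $q=(y,t,0)$. Let $\sigma$ be the reflection in $P$. By changing one coordinate of $y$ we find points $a_j\notin P$ with $a_j\to q$ such that $g$ fixes both $a_j$ and $\sigma(a_j)$. Blow up at $q$ at the scales $|a_j-q|$, and call the limit $g_\infty$. The map $\sigma g_\infty\sigma g_\infty^{-1}$ fixes the origin and a point off the mirror. By Proposition~\ref{P:Mirror}(i), $g_\infty$ preserves the mirror. By Lemma~\ref{L:Stable}(i), $g$ preserves $P$ near $q$.
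\end{proof}

\begin{proposition}[Unique continuation]\label{P:UC}
If a local map $g$ is the identity on the core of a cell in its domain, then it is the identity on the component of the domain that contains this cell.
\end{proposition}

\begin{proof}
Let $K$ be such a cell. Apply Lemma~\ref{L:Rod} with $m=d-1$ and $t\in\CC\cap(0,1)$, in each coordinate direction. No segment is reversed, because $\CC$ is perfect. If $R$ is the cube of $K$, we find that $g$ is the identity on the frame of $K$, and so on the cores of all its children. By induction and continuity, $g$ is the identity on $K$.

Let $K'$ be a cell in the domain that has a facet in common with $K$. Taking for $R$ the union of the two cubes, we find that $g$ is the identity on the core of $K'$. Every point of the component is reached by a gallery of small cells that starts in $K$.
\end{proof}

\begin{proposition}[Discreteness]\label{P:Discrete}
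For every ball $B\sub M$ and every distortion function $\eta'$ there is $\eps>0$ with the following property. If an $\eta'$-quasisymmetric local map defined on $B$ moves each point by less than $\eps$, then it is the identity on a nonempty open set.
\end{proposition}

\begin{proof}
Let $g_j$ be such maps that converge uniformly to the identity. It suffices to prove the conclusion for large $j$. Choose a full vertex in $B$ as the origin. The ranges of the $g_j$ eventually contain a fixed ball about it.

By Lemma~\ref{L:Stable}(i), for large $j$ the map $g_j$ preserves the $d$ coordinate hyperplanes in a fixed neighborhood of the origin. By Lemma~\ref{L:Stable}(iii) it is then the identity on the part of $M$ in the $(x_1,x_2)$-plane, in a smaller fixed neighborhood. Rescale so that $[-1,1]^d$ is a union of $2^d$ cubes of cells and lies well inside this neighborhood.

By Lemma~\ref{L:Conn}(ii), the part of $M$ in $(-1,1)^d$ on one side of a coordinate hyperplane is connected. Its image under $g_j$ avoids this hyperplane. So for large $j$ the image lies on the same side.

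The map $g_j$ fixes $\CC^2\times\{0\}$. Applying Lemma~\ref{L:Rod} with $[\alpha,\beta]=[-1,1]$ and $t=0$, successively for $m=2,\dots,d-1$, we see that it fixes $\CC^d$. Now use Proposition~\ref{P:UC}.
\end{proof}

\section{Proof of Theorems~\ref{T:Main} and~\ref{T:Rigid}}\label{S:Proofs}

\begin{proof}[Proof of Theorem~\ref{T:Rigid}]
Suppose first that $M$ satisfies the conclusion of Theorem~\ref{T:Main}. A weak tangent is an increasing union of bounded connected open sets, and each bounded open subset is homothetic to an open subset of the sponge. So every quasisymmetric map of a weak tangent of $M$ onto a weak tangent of any sponge is a similarity. In particular, $M$ is uniform.

Conversely, let $M$ be uniform. Let $M'=M(d',N',A')$, and let $f\colon U\to U'$ be a quasisymmetric homeomorphism between connected open subsets of $M$ and $M'$.

\smallskip\noindent
\emph{Step 1: a functional equation.} Consider a cell in $U$, or two cells in $U$ with a common facet. Let $L$ be a segment in the union of their frames that runs through their full length in a coordinate direction $e$. For every large $n$ it lies in a row $K_1,K_2,\dots$ of $n$-cells of the same total length. Let $\phi_i\colon M\to K_i$ be the homothety.

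Choose maps $\psi_i(x)=(N')^{l_i}x+v_i$, with integers $l_i\ge0$ and $v_i\in\Z^{d'}$, such that the image of $f_i=\psi_i\circ f\circ\phi_i$ meets the unit cube and has diameter in $[1,N']$. The maps $f_i$ lie in a compact family of embeddings that does not depend on $n$. Each set $\psi_i(M')$ is a union of integer translates of $M'$. So its intersection with a large fixed ball has only finitely many possible forms.

Let $B$ be a ball in $M$ with $2B\sub(0,1)^d$. By the fact at the end of Section~\ref{S:Cells}, $f_i(2B)$ contains a neighborhood of $f_i(B)$ of definite size in $\psi_i(M')$.

By the pigeonhole principle there are $i<j\le m_0$, with $m_0$ independent of $n$, such that $\psi_i(M')$ and $\psi_j(M')$ agree in the large ball, and $f_i$ and $f_j$ are as close as we wish. Then $f_i^{-1}\circ f_j$ is a local map on $B$ that is close to the identity. By Proposition~\ref{P:Discrete} it is the identity on a nonempty open set. This means that
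\begin{equation}\label{E:Func}
f\circ\tau=\psi\circ f
\end{equation}
on a nonempty open subset of $K_i$. Here $\tau(x)=x+\eps_ne$ with $0<\eps_n\le m_0N^{-n}$, and $\psi=\psi_j^{-1}\circ\psi_i$ has the form $\psi(x)=\lambda_nx+b_n$, where $\lambda_n$ is a power of $N'$.

\smallskip\noindent
\emph{Step 2: continuation along the row.} Let $R$ be the set of $x\in M$ such that $x$ and $\tau(x)$ lie in the interior of the box formed by the row. It is open and connected by Lemma~\ref{L:Conn}(ii). We claim that \eqref{E:Func} holds on all of $R$.

The map $G=\psi\circ f\circ\tau^{-1}\circ f^{-1}$ takes the connected open set $V=f(\tau(R))\sub M'$ onto an open subset of $\psi(M')$. It is the identity on a nonempty open set, and we have to show that it is the identity on $V$. Some care is needed, because $M'$ and $\psi(M')$ are different sets. At every sufficiently fine level, however, both are unions of copies of $M'$ in cubes of the same grid.

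Let $K,K'\sub V$ be cells of $M'$ of such a level with a common facet, and suppose that $G$ is the identity on $K$. Then $K$ is also a cell of $\psi(M')$. Pick $q\in K$ in the relative interior of the facet. Since $G$ is injective, it maps the points of $K'\setminus K$ near $q$ to points near $q$ outside $K$. So $K'$ is a cell of $\psi(M')$ as well.

Thus $M'$ and $\psi(M')$ agree in the interior of the union of the two cubes, and their common part $\Omega$ is connected. Suppose that $z\in\Omega$ lies in the closure of the interior of the fixed set of $G$. Then $f^{-1}\circ G\circ f$ is a local map of $M$ near $f^{-1}(z)$. By Proposition~\ref{P:UC}, $G$ is the identity near $z$. Hence $G$ is the identity on $\Omega$, and on $K'$.

Every point of $V$ is reached by a gallery of small cells in $V$ whose first cell is fixed pointwise. The claim follows.

\smallskip\noindent
\emph{Step 3: $f$ is affine.} By continuity,
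$$
f(x+\eps_ne)=\lambda_nf(x)+b_n
$$
whenever $x$ and $x+\eps_ne$ lie in the row. Subtracting these equations for two fixed interior points of $L$, we see that $\lambda_n\to1$. So $\lambda_n=1$ for large $n$. A continuous function on a segment whose increments of length $\eps_n\to0$ are constant is affine. Thus $f$ is affine on every segment $L$ as in Step~1. Moreover, for large $n$ it has the same slope $b_n/\eps_n$ on all parallel segments of this kind in the row of $n$-cells around $L$.

Let $K\sub U$ be a cell. On its core, $f$ is affine in each variable separately, and so agrees with a polynomial map. Each partial derivative of this polynomial is constant on a product of infinite sets, and is therefore constant. So $f$ is affine on the core of $K$, and hence on its frame. The frame contains the cores of the children, which span $\R^d$. By induction and continuity, $f$ is affine on $K$.

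For two cells with a common facet, the two affine maps agree on this facet and have the same slope in the transversal direction. Since $U$ is connected, $f$ is the restriction of a single affine map. Its linear part $T$ is injective. Indeed, otherwise $f$ would collapse a direction. The differences of points in a frame that lie on two orthogonal segments need not fill an open set, so we argue differently: for $v\in\R^d$ and a cell $K\sub U$, the same argument as above applies to $f^{-1}$, because Propositions~\ref{P:UC} and~\ref{P:Discrete} transfer to $M'$ by conjugating with $f$ and with homotheties between cells. More precisely, Step~1 uses discreteness only on a ball in the interior of a cell, which may be moved into $U'$, and Step~2 for $f^{-1}$ uses unique continuation in $M$. So $f^{-1}$ is affine as well. Since $U$ and $U'$ span their ambient spaces, $T$ is invertible and $d'=d$.

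\smallskip\noindent
\emph{Step 4: $f$ is a similarity.} Let $H\sub GL_d(\R)$ be the set of positive multiples of the linear parts of affine local maps of $M$. It is a group. Indeed, the range of one such map and the domain of another contain cells, and the homothety between these cells is a local map on the interior of the cube.

The elements of $H$ have bounded eccentricity. To see this, restrict an affine local map to a small cell and compose it with a homothety, so as to obtain a contraction of this cell into the interior of its cube. Blowing up at the fixed point, we see that the linear part of this contraction preserves a weak tangent $Y$. It is $\eta$-quasisymmetric on $Y$, and so is its inverse. Since $Y$ contains the vertices of a cube, the eccentricity is bounded in terms of $\eta$.

It follows that $H$ preserves an inner product up to scale. Let $\Sigma$ be the group of signed permutation matrices. The symmetries of the cells of $M$ and of $M'$ show that $H$ contains both $\Sigma$ and $T^{-1}\Sigma T$. Up to scale, the only inner product invariant under $\Sigma$ is the standard one. Hence $T$ is a multiple of an orthogonal map.
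\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main} and Corollary~\ref{C:Global}]
Theorem~\ref{T:Main} follows from Theorems~\ref{T:Rigid} and~\ref{T:Uniform}. A similarity of $M$ onto $M'$ preserves convex hulls. So it is a symmetry of the unit cube, and such a symmetry preserves $M$. This gives parts (i) and (ii) of the corollary, since the boundary of a non-elementary hyperbolic group has infinitely many quasisymmetric self-maps. Part (iii) was deduced at the beginning of the previous proof.
\end{proof}

\begin{rem}
Conditions (a) and (b) were used only for \eqref{E:phi} and \eqref{E:Growth}. For the classical Menger sponge, \eqref{E:phi} holds with $\varphi(x)=x$ for every $p>\log20/\log3$. So its rigidity would follow from Proposition~\ref{P:Lower} for one such exponent. Our proof of \eqref{E:Growth} needs the length of the bars to outweigh the constant in Lemma~\ref{L:Gehring}, and it gives nothing in this case.
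\end{rem}

\begin{thebibliography}{CEHM}

\bibitem[An]{An} R.~D.~Anderson, \emph{One-dimensional continuous curves and a homogeneity theorem}, Ann. of Math. 68 (1958), 1--16.

\bibitem[BKM]{BKM} M.~Bonk, B.~Kleiner, and S.~Merenkov, \emph{Rigidity of Schottky sets}, Amer. J. Math. 131 (2009), 409--443.

\bibitem[BLM]{BLM} M.~Bonk, M.~Lyubich, and S.~Merenkov, \emph{Quasisymmetries of Sierpi\'nski carpet Julia sets}, Adv. Math. 301 (2016), 383--422.

\bibitem[BM13]{BM13} M.~Bonk and S.~Merenkov, \emph{Quasisymmetric rigidity of square Sierpi\'nski carpets}, Ann. of Math. 177 (2013), 591--643.

\bibitem[BM20]{BM20} M.~Bonk and S.~Merenkov, \emph{Square Sierpi\'nski carpets and Latt\`es maps}, Math. Z. 296 (2020), 695--718.

\bibitem[Bo]{Bo} M.~Bourdon, \emph{Une caract\'erisation alg\'ebrique des hom\'eomorphismes quasi-M\"obius}, Ann. Acad. Sci. Fenn. Math. 32 (2007), 235--250.

\bibitem[BK]{BK} M.~Bourdon and B.~Kleiner, \emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn. 7 (2013), 39--107.

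\bibitem[BP00]{BP00} M.~Bourdon and H.~Pajot, \emph{Rigidity of quasi-isometries for some hyperbolic buildings}, Comment. Math. Helv. 75 (2000), 701--736.

\bibitem[BP03]{BP03} M.~Bourdon and H.~Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003), 85--108.

\bibitem[CEHM]{CEHM} D.~Cohen-Steiner, H.~Edelsbrunner, J.~Harer, and Y.~Mileyko, \emph{Lipschitz functions have $L_p$-stable persistence}, Found. Comput. Math. 10 (2010), 127--139.

\bibitem[He]{He} J.~Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, New York, 2001.

\bibitem[HK]{HK} J.~Heinonen and P.~Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998), 1--61.

\bibitem[HW]{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton Univ. Press, 1941.

\bibitem[MT]{MT} J.~M.~Mackay and J.~T.~Tyson, \emph{Conformal dimension: theory and application}, Univ. Lecture Series 54, Amer. Math. Soc., 2010.

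\bibitem[WW]{WW} X.~Wang and F.~Wen, \emph{Quasisymmetry of self-similar carpets}, arXiv:2611.13725.

\bibitem[Xi]{Xi} X.~Xie, \emph{Quasi-isometric rigidity of Fuchsian buildings}, Topology 45 (2006), 101--169.

\bibitem[ZS]{ZS} J.~Zeng and W.~Su, \emph{Quasisymmetric rigidity of Sierpi\'nski carpets $F_{n,p}$}, Ergodic Theory Dynam. Systems 35 (2015), 1658--1680.

\end{thebibliography}

\end{document}
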